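\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Heis}{\mathsf{Heis}}
\newcommand{\gr}{\mathsf{gr}\,}
\newcommand{\tD}{\mathtt{D}}
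\newcommand{\tR}{\mathtt{R}}
\newcommand{\eps}{\varepsilon}

\title[Proper affine actions]{Proper affine actions of graph products and of three-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the groups which act properly discontinuously by affine transformations on a finite dimensional real vector space. We characterize them as the groups with a faithful representation whose norm outgrows the norm of its semisimplification.

Using this, we prove that the class of such groups is closed under free products, graph products and the reflection group trick. We also prove that it contains the fundamental group of every compact three-manifold. In particular, every compact aspherical three-manifold is homotopy equivalent to a complete affine manifold.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Which groups are fundamental groups of complete affine manifolds? Milnor \cite{Mil} showed that all torsion free virtually polycyclic groups are, and asked whether there are others. Margulis \cite{Mar} added the free groups, and Danciger--Gu\'eritaud--Kassel \cite{DGK} added the right-angled Coxeter groups, hence all virtually special groups. Each of these constructions uses the geometry of the particular group. In this article we prove a combination theorem which accepts arbitrary proper affine actions as input, and we use it to answer the question for all three-manifold groups.

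\smallskip
\paragraph{\textbf{Objects of study}}

We call a group \emph{affinely proper} if it is isomorphic to a subgroup of $\GL(\sV)\ltimes\sV$ acting properly discontinuously on $\sV$, for some finite dimensional real vector space $\sV$. The torsion free affinely proper groups are exactly the fundamental groups of complete affine manifolds. A real function on a set \emph{tends to infinity} if all its sublevel sets are finite.

All graphs are simplicial, except for those underlying graphs of groups. Given a finite graph $\Upsilon$ and a group $\Gamma_v$ for each vertex $v$, the \emph{graph product} is the quotient of the free product of the $\Gamma_v$ in which $\Gamma_v$ and $\Gamma_w$ commute whenever $v$ and $w$ are adjacent. For any graph $I$, finite or not, the \emph{right-angled Coxeter group} $\sW(I)$ is generated by involutions $s_i$, one for each vertex $i$, with $s_i$ and $s_j$ commuting whenever $i$ and $j$ are adjacent. A group $\sP$ acting on $I$ acts on $\sW(I)$, so we can form $\sW(I)\rtimes\sP$. Such groups are called graph-wreath products in \cite{KM}.

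\smallskip
\paragraph{\textbf{Statements of main results}}

Our first result turns properness into a comparison of two norms. We write $\rho^{ss}$ for the semisimplification of a representation $\rho$.

\begin{theorem}[see Corollary \ref{cor.crit} and Proposition \ref{prop.hom}]\label{thm.crit}
For a group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is affinely proper.
\item $\Gamma$ has a faithful finite dimensional real representation $\rho$ such that $\|\rho(\gamma)\|/\|\rho^{ss}(\gamma)\|$ tends to infinity.
\item $\Gamma$ embeds in a real linear algebraic group $\sG$ so as to act properly discontinuously on $\sG/\sH$, where $\sH$ is a closed subgroup containing a maximal reductive subgroup of $\sG$.
\end{enumerate}
\end{theorem}

The combination theorem applies to the following data.

\begin{hypothesis}\label{hyp}
We are given a finite graph $\Upsilon$ with vertices $1,\dots,p$. For each vertex $v$ we are given an affinely proper group $\Gamma_v$ and a graph $I_v$, called a \emph{block}, on which $\Gamma_v$ acts freely on vertices and with finitely many orbits of vertices and edges.

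The graph $I$ is obtained from the disjoint union of the blocks by joining every vertex of $I_v$ to every vertex of $I_w$ whenever $v$ and $w$ are adjacent in $\Upsilon$. The group $\sP=\Gamma_1\times\dots\times\Gamma_p$ acts on $I$ block by block.
\end{hypothesis}

\begin{theorem}[see Theorem \ref{thm.main}]\label{thm.mainintro}
Under Hypothesis \ref{hyp}, the group $\sW(I)\rtimes\sP$ is affinely proper.
\end{theorem}

Its two main consequences are as follows.

\begin{theorem}[see Corollary \ref{cor.gp}]\label{thm.gp}
Every graph product of affinely proper groups is affinely proper. In particular, the free product of two affinely proper groups is affinely proper.
\end{theorem}

\begin{theorem}[see Theorem \ref{thm.three}]\label{thm.threeintro}
Every finitely generated fundamental group of a three-manifold is affinely proper.
\end{theorem}

We also show that every affinely proper group with a finite classifying space is a retract of an affinely proper fundamental group of a closed aspherical manifold (Corollary \ref{cor.davis}). The dimensions of our actions are large, and we make no claim about cocompact actions, which are the subject of Auslander's conjecture.

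\smallskip
\paragraph{\textbf{Comparison with previous papers}}

Proper actions of free groups with prescribed Zariski closure were built from Margulis invariants in \cite{Mar,AMS,Smi}, and further proper actions of surface groups were found in \cite{BCS}; see \cite{DDGS} for a survey. Our starting point is the observation of Ghosh \cite{Gho} that the norm of the Margulis invariant of $(g,X)$ is a rational function of $(g,X)$. We work with a related rational function, which is defined on the whole affine group and decides properness by itself. It plays the role that the Cartan projection has in the criterion of Benoist \cite{Ben} and Kobayashi \cite{Kob}.

The closest earlier result is the theorem of \cite{DGK}, which is the case of Theorem \ref{thm.mainintro} where all the $\Gamma_v$ are trivial. We reprove that case along the way. From \cite{DGK} we take the idea of differentiating a family of reflection representations of Tits and Vinberg \cite{Vin}. Two things are new:
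\begin{enumerate}
\item we encode an arbitrary proper affine action in the second order deformation of an infinite Cartan matrix of finite rank;
\item we replace the contraction estimates of \cite{DGK} by the positivity of the coefficients of a polynomial. This is a form of Tits' lemma on positive roots, and it remains usable with infinitely many reflections.
\end{enumerate}

Linearity passes to graph products \cite{HW,BN}, and the existence of a discrete faithful representation passes to free products \cite{DGK2}. For proper affine actions we know of no earlier statement of this kind, even for the free product of $\Z$ with the integer Heisenberg group.

For hyperbolic and mixed three-manifolds, Theorem \ref{thm.threeintro} follows from \cite{DGK} and virtual specialness \cite{Agol,PW}. The new case is that of closed graph manifolds with no metric of nonpositive curvature. Their groups are not virtually special \cite{Liu}, and even their linearity was established only in 2026, by Wise \cite{Wis} and Wu--Ye \cite{WY}. We do not use these two papers, so we obtain another proof of linearity. As in \cite{Wis}, Seifert fibers are sent to the center of a Heisenberg group. Bending along edge groups to gain injectivity goes back to Shalen \cite{Sha}.

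\section*{Outline of the article}

Section \ref{sec.prelim} collects elementary facts on proper actions and graphs of groups. Section \ref{sec.alg} proves the equivalence of (1) and (2) in Theorem \ref{thm.crit}. Section \ref{sec.comb} proves Theorem \ref{thm.mainintro}, and Section \ref{sec.appli} derives its consequences. Condition (3) of Theorem \ref{thm.crit} is treated in the appendix.

\numberwithin{theorem}{subsection}
\numberwithin{equation}{subsection}

\section{Preliminaries}\label{sec.prelim}

In this section we record two general lemmas. From now on, \emph{proper} means properly discontinuous.

\subsection{Proper actions}

\begin{lemma}\label{lem.elem}
\begin{enumerate}
\item Subgroups, finite direct products and finite index overgroups of affinely proper groups are affinely proper.
\item Let $N$ be a normal subgroup of $\Gamma$ with $\Gamma/N$ affinely proper. If $\Gamma$ has an affine action whose restriction to $N$ is faithful and proper, then $\Gamma$ is affinely proper.
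\end{enumerate}
\end{lemma}
\begin{proof}
The cases of subgroups and products are clear. If $\Gamma'$ has index $k$ in $\Gamma$ and acts faithfully and properly on $\sV\neq0$, then $\Gamma$ embeds in $(\Gamma')^k\rtimes\mathfrak{S}_k$, which acts faithfully and properly on $\sV^k$.

For (2), take the product of the given action with a faithful proper action of $\Gamma/N$. It is faithful. The elements $\gamma$ with $\gamma C\cap C\neq\emptyset$, for a given compact set $C$, lie in finitely many cosets of $N$ because of the second factor. Each coset contains finitely many of them because of the first.
\end{proof}

By Milnor's theorem \cite{Mil} and Lemma \ref{lem.elem}, virtually polycyclic groups are affinely proper.

\subsection{Graphs of groups}

Consider a finite graph of groups with vertex groups $\pi_v$ and edge groups $T_e=T_{\bar e}$. For an oriented edge $e$ with origin $v$, let $i_e:T_e\to\pi_v$ be the inclusion.

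\begin{lemma}\label{lem.bend}
Let $L=N\rtimes C$ be a group. Suppose we have injective homomorphisms $\phi_v:\pi_v\to L$, homomorphisms $\kappa_e=\kappa_{\bar e}:T_e\to C$ and elements $g_e\in L$ such that, for every oriented edge $e$ with origin $v$,
\[\phi_v\circ i_e=g_e\,\kappa_e\,g_e^{-1}\qquad\text{and}\qquad\phi_v^{-1}(g_eCg_e^{-1})=i_e(T_e).\]
Then the fundamental group of the graph of groups embeds in $(N*F)\rtimes C$, where $F$ is a finitely generated free group on which $C$ acts trivially.
\end{lemma}
\begin{proof}
Let $F$ be generated by letters $r_e$ subject only to $r_{\bar e}=r_e^{-1}$. Then $(N*F)\rtimes C$ is the multiple HNN extension of $L$ with stable letters $r_e$ centralizing $C$.

The path group of the graph of groups is generated by the $\pi_v$ and letters $t_e$, with relations $t_{\bar e}=t_e^{-1}$ and $t_e^{-1}i_e(a)t_e=i_{\bar e}(a)$. These relations are respected by the maps $\phi_v$ together with $t_e\mapsto g_er_eg_{\bar e}^{-1}$.

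A nontrivial element of the fundamental group either lies in the base vertex group, where our map is injective, or is a loop $a_0t_{e_1}a_1\cdots t_{e_k}a_k$ with $k\geq1$ in which $e_{j+1}=\bar e_j$ implies $a_j\notin i_{e_{j+1}}(T_{e_{j+1}})$. In the image of such a loop, the element of $L$ between $r_{e_j}$ and $r_{e_{j+1}}$ is $g_{\bar e_j}^{-1}\phi_v(a_j)g_{e_{j+1}}$, where $v$ is the origin of $e_{j+1}$. It is not in $C$ when $e_{j+1}=\bar e_j$. So the image is nontrivial by Britton's lemma.
\end{proof}

\section{Algebraicity}\label{sec.alg}

In this section we express properness through matrix coefficients. We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix.

\subsection{A rational gauge}

For $a=(g,X)\in\GL(n,\R)\ltimes\R^n$ and an indeterminate $\eps$, put
\[\hat a=\begin{pmatrix}g&X\\0&1\end{pmatrix},\qquad\hat a_\eps=\begin{pmatrix}g&\eps X\\0&1\end{pmatrix}.\]
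Both $a\mapsto\hat a$ and $a\mapsto\hat a_\eps$ are homomorphisms. We define
\[\Delta(a)=\det(1+gg^t)\geq1,\qquad\tD(a)=X^t(1+gg^t)^{-1}X\geq0.\]

\begin{lemma}\label{lem.gauge}
A subgroup $\Gamma\subset\GL(n,\R)\ltimes\R^n$ acts properly on $\R^n$ if and only if $\tD$ tends to infinity on $\Gamma$. In that case $|\hat a|$ tends to infinity as well.
\end{lemma}
\begin{proof}
The map $a$ sends $Y$ to $Z$ if and only if $X=A(Z,Y)$, where $A$ is the surjective linear map $(Z,Y)\mapsto Z-gY$. The least squared norm of a solution is $X^t(AA^t)^{-1}X$, and $AA^t=1+gg^t$. Hence
\[\tD(a)=\min\{|Y|^2+|Z|^2\mid gY+X=Z\}.\]
This gives the first claim. The second follows from $\tD(a)\leq|X|^2$.
\end{proof}

\begin{remark}
Suppose $g$ is symmetric and $gX=X$, so that $X$ is the translation vector which defines the Margulis invariant of $a$. Then $\tD(a^k)=k^2|X|^2/2$.
\end{remark}

We write $\wedge M$ for the matrix of all minors of $M$, that is, for the action of $M$ on the full exterior algebra.

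\begin{lemma}\label{lem.minors}
The sum of the squares of the entries of $\wedge\hat a_\eps$ equals
\[\Delta(a)\big(2+\tD(a)\,\eps^2\big).\]
\end{lemma}
\begin{proof}
By the Cauchy--Binet formula this sum is
\[\det(1+\hat a_\eps\hat a_\eps^t)=\det\begin{pmatrix}1+gg^t+\eps^2XX^t&\eps X\\ \eps X^t&2\end{pmatrix}=2\det\Big(1+gg^t+\frac{\eps^2}{2}XX^t\Big).\]
We conclude with the identity $\det(M+cXX^t)=\det(M)(1+cX^tM^{-1}X)$.
\end{proof}

\subsection{Spaces of splittings}

Let $\rho$ be a representation of a group $\Gamma$ on a finite dimensional real vector space $\sE$ preserving a flag $0=\sE_0\subset\dots\subset\sE_k=\sE$. Let $\gr\rho$ be the induced representation on $\gr\sE=\bigoplus_j\sE_j/\sE_{j-1}$.

A \emph{splitting} is a linear map $s:\gr\sE\to\sE$ whose restriction to each $\sE_j/\sE_{j-1}$ is a section of $\sE_j\to\sE_j/\sE_{j-1}$. Splittings are invertible. They form an affine space $\cS$, on which $\Gamma$ acts affinely by
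\[\gamma\cdot s=\rho(\gamma)\circ s\circ\gr\rho(\gamma)^{-1}.\]

\begin{proposition}\label{prop.split}
Any subgroup of $\Gamma$ on which $\|\rho(\gamma)\|/\|\gr\rho(\gamma)\|$ tends to infinity acts properly on $\cS$.
\end{proposition}
\begin{proof}
If $\gamma\cdot s=s'$, then $\rho(\gamma)=s'\circ\gr\rho(\gamma)\circ s^{-1}$. So the ratio is at most $\|s'\|\,\|s^{-1}\|$, which is bounded when $s$ and $s'$ stay in a compact set.
\end{proof}

\begin{corollary}[refer to Theorem \ref{thm.crit}]\label{cor.crit}
A group is affinely proper if and only if it has a faithful representation $\rho$ such that $\|\rho(\gamma)\|/\|\rho^{ss}(\gamma)\|$ tends to infinity.
\end{corollary}
\begin{proof}
Given $\rho$, apply Proposition \ref{prop.split} to a composition series. The action on $\cS\times\sE$ is faithful and proper.

Conversely, let $\Gamma\subset\GL(n,\R)\ltimes\R^n$ act properly. The representation $\rho(a)=\wedge\hat a$ is faithful and preserves the subspace $\wedge\R^n\subset\wedge\R^{n+1}$, with $\gr\rho(a)=\wedge\hat a_0$. By Lemma \ref{lem.minors},
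\[|\rho(a)|^2/|\gr\rho(a)|^2=1+\tD(a)/2,\]
which tends to infinity by Lemma \ref{lem.gauge}. Finally, $\|\rho^{ss}\|$ is at most a constant times $\|\gr\rho\|$.
\end{proof}

\section{Combination theorem}\label{sec.comb}

In this section we prove Theorem \ref{thm.mainintro}. We call a pair $(i,j)$ of vertices of a graph \emph{free} if $i$ and $j$ are distinct and not adjacent.

\subsection{Positivity}

A sequence $(i_1,\dots,i_m)$ of vertices is \emph{reduced} if any two occurrences of a vertex $i$ are separated by a vertex forming a free pair with $i$. A shortest word for an element of $\sW(I)$ is reduced. Conversely, a nonempty reduced sequence represents a nontrivial element, by Tits' solution of the word problem \cite[Section 3.4]{Dav}.

Fix a reduced sequence. For $1\leq k\leq m$, let $k'$ be the largest index less than $k$ with $i_{k'}=i_k$, and let $k'=0$ if there is none. Put
\[\Omega_k=\{j\mid k'<j<k\text{ and }(i_k,i_j)\text{ is free}\}.\]
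Take indeterminates $\xi_i$ for the vertices and $\beta_{ij}$ for the ordered free pairs. We define polynomials $u_k$, linear in the $\xi_i$, by
\begin{equation}\label{eq.rec}
u_k=\sum_{j\in\Omega_k}(2+\beta_{i_ki_j})\,u_j+\begin{cases}\xi_{i_k}&\text{if }k'=0,\\-u_{k'}&\text{if }k'>0.\end{cases}
\end{equation}
We write $f\succeq h$ if all coefficients of $f-h$ are nonnegative.

\begin{lemma}\label{lem.pos}
\begin{enumerate}
\item We have $u_k\succeq\sum_{j\in\Omega_k}(1+\beta_{i_ki_j})u_j\succeq0$ for all $k$.
\item At real values $\beta_{ij}\geq B\geq1$ and $\xi_i\geq1$, we have $u_k\geq1$. Moreover, $u_k\geq Bu_j$ whenever $j<k$ and the vertices $i_j,i_k$ are equal or form a free pair.
\item At $\beta_{ij}=1$ and $0\leq\xi_i\leq\Xi$, we have $u_1+\dots+u_m\leq4^m\Xi/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $k'>0$. Then $\Omega_k$ is nonempty, as the sequence is reduced. Let $l$ be its least element. We cannot have $k'<l'$, since $l'$ would then belong to $\Omega_k$. Also $l'\neq k'$, since $i_l\neq i_k$. Therefore
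\begin{equation}\label{eq.l}
l\in\Omega_k\quad\text{and}\quad k'\in\Omega_l.
\end{equation}

We prove (1) by induction on $k$. The case $k'=0$ is immediate. If $k'>0$, then \eqref{eq.l} and the induction hypothesis give $u_l\succeq u_{k'}$, so
\[u_k-\sum_{j\in\Omega_k}(1+\beta_{i_ki_j})u_j=\sum_{j\in\Omega_k}u_j-u_{k'}\succeq u_l-u_{k'}\succeq0.\]

We prove (2) by induction as well. If $k'=0$, then $u_k\geq\xi_{i_k}\geq1$. If $k'>0$, then (1) and \eqref{eq.l} give $u_k\geq Bu_l\geq Bu_{k'}\geq1$. Now let $j$ be as in (2). If $j>k'$, then $j\in\Omega_k$ and (1) applies. If $j\leq k'$, then $u_k\geq Bu_{k'}\geq Bu_j$.

Finally, (3) follows by induction from $u_k\leq\Xi+3(u_1+\dots+u_{k-1})$.
\end{proof}

\subsection{A Cartan matrix of finite rank}

For the rest of this section we assume Hypothesis \ref{hyp}. We enlarge each block $I_v$ to a block $J_v$ by adding one free $\Gamma_v$-orbit of isolated vertices, and we pick a vertex $o_v$ in this orbit. Let $J\supset I$ be the graph built from the blocks $J_v$ as in Hypothesis \ref{hyp}. Note that $(i,o_v)$ is free for every $i\in I_v$.

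Let $\cA=\R[\eps]/(\eps^3)$. A bar denotes reduction modulo $\eps$.

\begin{proposition}\label{prop.cartan}
Let $B\geq1$. There are a free $\cA$-module $\sE$ of finite rank with an $\cA$-linear action of $\sP$, and $\sP$-equivariant families of vectors $e_i\in\sE$ and $\cA$-linear forms $\alpha_i:\sE\to\cA$ indexed by the vertices of $J$, such that:
\begin{enumerate}
\item[(a)] $\alpha_i(e_i)=-2$, and $\alpha_i(e_j)=0$ when $i$ and $j$ are adjacent;
\item[(b)] for each free pair, $\alpha_i(e_j)=2+b_{ij}(1+\delta_{ij}\eps^2)$ with real numbers $b_{ij}\geq B$ and $\delta_{ij}\geq1$;
\item[(c)] for each $L$, the numbers $b_{ij}$ with $\delta_{ij}\leq L$ are bounded;
\item[(d)] there is $C>0$ with $\|\bar e_i\|\leq Cb_{o_vi}$ and $\|\bar\alpha_i\|\leq Cb_{io_v}$ for all $v$ and all $i\in I_v$, and the function $i\mapsto b_{o_vi}$ tends to infinity on $I_v$.
\end{enumerate}
\end{proposition}
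\begin{proof}
We first define a $\sP$-invariant matrix $c:J\times J\to\cA$ and then realize it as $\alpha_i(e_j)$.

$\diamond$ \emph{The matrix.} Let $c^\flat(i,j)$ be $-2$ if $i=j$, be $0$ if $i$ and $j$ are adjacent, and be $2+B(1+\eps^2)$ if $(i,j)$ is free. For $i$ and $j$ in different blocks, put $c(i,j)=c^\flat(i,j)$. This value depends only on the two blocks.

Now fix $v$ and realize $\Gamma_v$ as a group of affine transformations acting properly. Choose a finite set $R_v$ of representatives for the orbits of vertices of $J_v$. There is a finite set $S\subset\Gamma_v$, containing the identity, such that $(r,ar')$ is free for all $r,r'\in R_v$ and $a\notin S$. Let $d=2\,\#S$. For $a\in\Gamma_v$ and $s\in S$ put
\[q(a)=\prod_{s\in S}|\hat a-\hat s|^2,\qquad\chi_s(a)=\prod_{t\in S\setminus\{s\}}\frac{|\hat a-\hat t|^2}{|\hat s-\hat t|^2}.\]
With a constant $\tau>0$ to be chosen, define
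\[f_{rr'}(a)=\tau\,q(a)\Delta(a)\big(2+(4+\tD(a))\eps^2\big)+\sum_{s\in S}c^\flat(r,sr')\chi_s(a).\]
Set $c(hr,har')=f_{rr'}(a)$ for $h,a\in\Gamma_v$. This is well defined because the action on vertices is free. For $a\in S$ we have $f_{rr'}(a)=c^\flat(r,ar')$.

By Lemma \ref{lem.gauge}, $|\hat a|\geq1$ tends to infinity. Also, $q$ does not vanish outside $S$. Hence, on $\Gamma_v\setminus S$, the ratio $q(a)/|\hat a|^d$ lies between two positive constants, and the functions $1/q$ and $\chi_s/q$ are bounded. Since $\Delta\geq1$, we can choose $\tau$ so large that, for all $a\notin S$,
\[f_{rr'}(a)=2+b\,(1+\delta\eps^2)\]
with
\[B\leq\tfrac32\tau q(a)\Delta(a)\leq b\leq\tfrac52\tau q(a)\Delta(a),\qquad b\delta\geq\tfrac34\tau q(a)\Delta(a)(4+\tD(a)).\]
In particular $\delta\geq1+\tD(a)/4$. Thus $c$ has the form required in (a) and (b). By Lemma \ref{lem.gauge}, a bound on $\delta$ leaves finitely many possibilities for $a$, which gives (c). The last assertion of (d) holds because $q$ tends to infinity.

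$\diamond$ \emph{The module.} Consider the representation of $\Gamma_v$ over $\cA$ given by
\[\tR_v(a)=1\oplus\Big(\hat a^{\otimes d}\otimes(\wedge\hat a_\eps)^{\otimes2}\Big).\]
Each of $\hat a$ and $\wedge\hat a_\eps$ has an entry constantly equal to $1$. The functions $q$ and $\chi_s$ are polynomials of degree at most $d$ in the entries of $\hat a$. Moreover, in $\cA$,
\[\Delta(a)\big(2+(4+\tD(a))\eps^2\big)=(1+2\eps^2)\,\Delta(a)\big(2+\tD(a)\eps^2\big).\]
So by Lemma \ref{lem.minors} each $f_{rr'}$ is an $\cA$-linear combination of the entries of $\tR_v$.

For $r\in R_v$, let $\sE_r$ be the module of all square matrices over $\cA$ of the same size as $\tR_v$. Let $\Gamma_v$ act on it by left multiplication through $\tR_v$, and let the other factors of $\sP$ act trivially. Let $\sE$ be the direct sum of the $\sE_r$ over all $v$ and $r\in R_v$. For $a\in\Gamma_v$, put $e_{ar}=\tR_v(a)\in\sE_r$.

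For $r\in R_v$ we define $\alpha_r$ on each summand $\sE_{r'}$. If $r'\in R_v$, we take any linear form whose value at $\tR_v(a)$ is $f_{rr'}(a)$ for all $a$. If $r'\notin R_v$, we take $c(r,r')$ times the upper left entry. The upper left entry is $\sP$-invariant, so $\alpha_r$ is fixed by $\Gamma_w$ for $w\neq v$. Put $\alpha_{ar}=\alpha_r\circ a^{-1}$ for $a\in\Gamma_v$. Both families are $\sP$-equivariant, and $\alpha_i(e_j)=c(i,j)$ for all $i$ and $j$.

$\diamond$ \emph{The norms.} By Lemma \ref{lem.minors} we have $1\leq|\bar\tR_v(a)|\leq1+2|\hat a|^d\Delta(a)$. Hence $|\bar\tR_v(a)|$ is at most a constant times $b_{r,ar'}$ whenever $r,r'\in R_v$ and $(r,ar')$ is free. We may assume that $o_v\in R_v$. For $i=ar\in I_v$, the norm of $\bar e_i$ is then at most a constant times $b_{o_vi}$. The norm of $\bar\alpha_i$ is at most a constant times $|\bar\tR_v(a^{-1})|$, hence at most a constant times $b_{r,a^{-1}o_v}=b_{io_v}$.
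\end{proof}

\subsection{Properness}

\begin{theorem}[refer to Theorem \ref{thm.mainintro}]\label{thm.main}
Under Hypothesis \ref{hyp}, the group $\sW(I)\rtimes\sP$ is affinely proper.
\end{theorem}
\begin{proof}
Each block has bounded degree, so the vertices of $I$ can be colored with a finite number $\nu$ of colors, adjacent vertices receiving different colors. We apply Proposition \ref{prop.cartan} with $B=16^\nu$ and let $s_i$ act on $\sE$ by
\[y\mapsto y+\alpha_i(y)e_i.\]
By (a) these maps are involutions, and they commute for adjacent vertices. By equivariance we get an $\cA$-linear representation $\rho$ of $\sW(I)\rtimes\sP$. As a real representation it preserves the flag $\eps^2\sE\subset\eps\sE\subset\sE$, and $\gr\rho$ is the sum of three copies of $\bar\rho$.

We will show that $\rho$ is faithful on $\sW(I)$ and that $\|\rho(w)\|/\|\bar\rho(w)\|$ tends to infinity on $\sW(I)$. Then $\sW(I)$ acts faithfully and properly on $\cS\times\sE$ by Proposition \ref{prop.split}. As $\sP$ is affinely proper, Lemma \ref{lem.elem} will finish the proof.

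$\diamond$ \emph{A matrix coefficient.} Let $w=s_{i_m}\cdots s_{i_1}$ be a shortest word, with $m\geq1$. For $y\in\sE$, put $y_0=y$, $u_k=\alpha_{i_k}(y_{k-1})$ and $y_k=y_{k-1}+u_ke_{i_k}$. Then
\begin{equation}\label{eq.expand}
\rho(w)y=y+\sum_{k=1}^mu_ke_{i_k}.
\end{equation}
If $k'>0$, then $\alpha_{i_k}(y_{k'})=-u_{k'}$. So the $u_k$ satisfy \eqref{eq.rec} with
\[\xi_i=\alpha_i(y),\qquad\beta_{ij}=b_{ij}(1+\delta_{ij}\eps^2).\]

Let $x=\sum_ve_{o_v}$ and $\lambda=\sum_v\alpha_{o_v}$. For $i\in I$, each of $\alpha_i(x)$ and $\lambda(e_i)$ is a sum of at least one and at most $p$ terms of the form $2+\beta$, where $\beta$ is attached to a free pair of $J$. Take $y=x$ and consider
\[U=\lambda(\rho(w)x)-\lambda(x)=\sum_{k=1}^m\lambda(e_{i_k})\,u_k.\]
By Lemma \ref{lem.pos} (1), $U$ is the value of a polynomial in the $\beta_{ij}$ with nonnegative coefficients. By Lemma \ref{lem.pos} (3) with $\Xi=3p$, the sum of these coefficients is at most $3p^24^m$.

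Define the \emph{weight} of a monomial $\prod\beta_{ij}^{n_{ij}}$ to be $\sum n_{ij}\delta_{ij}$. Then $U=U_0+U_2\eps^2$. Here $U_0$ is the sum of the terms of the polynomial evaluated at $\beta_{ij}=b_{ij}$, and $U_2$ is the same sum with each term multiplied by its weight.

$\diamond$ \emph{The size of $U_0$.} Some color occurs $t\geq m/\nu$ times in the sequence $(i_1,\dots,i_m)$. By Lemma \ref{lem.pos} (2), at its last occurrence $k$ we have $\bar u_k\geq B^{t-1}$. As $\bar\lambda(\bar e_{i_k})\geq B$, we obtain
\begin{equation}\label{eq.size}
U_0\geq B^t\geq16^m.
\end{equation}
In particular $\rho(w)\neq1$. We also have $U_0\geq b_{o_vi_k}$ whenever $i_k\in I_v$. So by \eqref{eq.size} and (d), a bound on $U_0$ bounds $m$ and confines the letters $i_k$ to a finite set. Thus $U_0$ tends to infinity as a function of $w$.

$\diamond$ \emph{An upper bound for $\bar\rho(w)$.} Let $\bar y$ be a unit vector of $\sE/\eps\sE$. By (d), we have $|\bar\alpha_i(\bar y)|\leq C\bar\alpha_i(\bar x)$ and $\|\bar e_i\|\leq C\bar\lambda(\bar e_i)$ for all $i\in I$. Each $\bar u_k$ is a linear form in the $\bar\xi_i$ with nonnegative coefficients. Therefore \eqref{eq.expand} gives
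\begin{equation}\label{eq.upper}
\|\bar\rho(w)\|\leq1+C^2U_0.
\end{equation}

$\diamond$ \emph{A lower bound for $\rho(w)$.} Fix $L\geq1$. A monomial of weight at most $L$ has degree at most $L$ and involves only pairs with $\delta_{ij}\leq L$. By (c), its value at $\beta_{ij}=b_{ij}$ is at most a constant $C_L$ independent of $w$. By \eqref{eq.size}, the total contribution of these monomials to $U_0$ is at most
\[3p^24^mC_L\leq3p^2C_L\sqrt{U_0}.\]
All other monomials have weight greater than $L$, so
\[U_2\geq L\big(U_0-3p^2C_L\sqrt{U_0}\big).\]
Since $U_0$ tends to infinity and $L$ is arbitrary, $U_2/U_0$ tends to infinity. Up to an additive constant, $U_2$ is a fixed real linear function of the matrix $\rho(w)$. Comparing with \eqref{eq.upper}, we conclude that $\|\rho(w)\|/\|\bar\rho(w)\|$ tends to infinity.
\end{proof}

\section{Applications}\label{sec.appli}

In this section we embed various groups, up to finite index, in the groups of Theorem \ref{thm.main}.

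\subsection{Graph products and aspherical manifolds}

\begin{corollary}[refer to Theorem \ref{thm.gp}]\label{cor.gp}
The graph product of affinely proper groups $\Gamma_v$ over a finite graph $\Upsilon$ is affinely proper.
\end{corollary}
\begin{proof}
Let $I_v$ be the set $\Gamma_v$, with no edges and with the action by left translation. Let $1_v\in I_v$ be the identity element. We map $\Gamma_v$ to $\sW(I)\rtimes\sP$ by
\[a\mapsto s_{1_v}\,a\,s_{1_v}=s_{1_v}s_{a1_v}\,a.\]
For adjacent $v$ and $w$ the images commute, so we get a homomorphism on the graph product.

Write a nontrivial element as a shortest product $a_1\cdots a_m$ with $a_k\in\Gamma_{v_k}$. Then no $a_k$ is trivial, and $(v_1,\dots,v_m)$ is a reduced sequence in $\Upsilon$. Let $h_k$ be the image of $a_1\cdots a_k$ in $\sP$, with $h_0$ trivial. The $\sW(I)$-component of the image of our element is
\[\prod_{k=1}^ms_{h_{k-1}1_{v_k}}\,s_{h_k1_{v_k}}.\]
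The two letters in each factor are distinct. Two equal letters therefore come from different factors $k<l$ with $v_k=v_l$. Between them there is a factor $j$ with $(v_j,v_k)$ free, and its letters form free pairs with them. So the word is reduced and the homomorphism is injective. We conclude by Theorem \ref{thm.main}.
\end{proof}

In particular, right-angled Artin and Coxeter groups of finite graphs are affinely proper. So are all groups which virtually embed in them, such as closed surface groups.

\begin{corollary}\label{cor.davis}
Let $\Gamma$ be an affinely proper group with a finite classifying space. Then $\Gamma$ is a retract of an affinely proper group which is the fundamental group of a closed aspherical manifold.
\end{corollary}
\begin{proof}
Thicken the classifying space to a compact manifold $N$, and give its boundary a flag triangulation. Let $I$ be the one-skeleton of the boundary of the universal cover of $N$. By Davis' reflection group trick \cite[Section 11.1]{Dav}, a finite index subgroup of $\sW(I)\rtimes\Gamma$ is the fundamental group of a closed aspherical manifold which retracts onto $N$. Theorem \ref{thm.main} applies with a single block.
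\end{proof}

\subsection{Graph manifolds}

We use three known results.
\begin{enumerate}
\item[(F1)] \cite[Lemma 2.1]{KL} A closed graph manifold which is not geometric has an orientable finite cover whose JSJ pieces are products of a circle with an orientable surface of genus at least two.
\item[(F2)] \cite[Theorem A]{WZ} Let $\pi$ be the fundamental group of a closed orientable irreducible three-manifold, and let $\pi_v$ be the group of a JSJ piece. Every finite index subgroup of $\pi_v$ contains $\pi'\cap\pi_v$ for some finite index normal subgroup $\pi'$ of $\pi$.
\item[(F3)] \cite[Lemma 3.2]{Neu} Let $\Sigma$ be a compact orientable surface of positive genus, and choose a partition of an integer $d\geq1$ for each boundary component. If the total number of parts has the parity of $d\chi(\Sigma)$, then $\Sigma$ has a connected cover of degree $d$ with these boundary degrees.
\end{enumerate}

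Let $\sQ=\sW(\Z)\rtimes\langle\zeta\rangle$, where $\Z$ denotes the graph in which consecutive integers are adjacent and $\zeta$ is the shift. In the upper half plane, the half circles of radius one centered on $\sqrt2\,\Z$ bound an infinite right-angled polygon. The reflections in its sides, together with the translation by $\sqrt2$, realize $\sQ$ as a lattice in the isometry group of the hyperbolic plane. This lattice has one cusp, with stabilizer $\langle\zeta\rangle$.

\begin{lemma}\label{lem.surf}
Let $\Sigma$ be a compact orientable surface of positive genus with boundary components $c_1,\dots,c_n$, where $n\geq1$, and let $b_1,\dots,b_n$ be positive integers. There are integers $m,\mu\geq1$ and a finite connected cover $\Sigma'$ of $\Sigma$ such that:
\begin{enumerate}
\item every boundary component over $c_j$ has degree $mb_j$;
\item some injective homomorphism $\pi_1(\Sigma')\to\sQ$ sends every boundary loop to a conjugate of $\zeta^{\pm\mu}$.
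\end{enumerate}
\end{lemma}
\begin{proof}
Choose a torsion free, orientation preserving, normal subgroup of finite index in $\sQ$ whose quotient surface has positive genus. It is the group of a compact surface $\Sigma_0$ with $n_0\geq1$ boundary loops. By normality, all of them are conjugate in $\sQ$ to $\zeta^{\pm\mu_0}$ for a single $\mu_0\geq1$. Choose positive integers $m$ and $m_0$ with
\begin{equation}\label{eq.count}
|\chi(\Sigma_0)|\sum_j\frac1{mb_j}=|\chi(\Sigma)|\,\frac{n_0}{m_0}.
\end{equation}
Let $t$ be a positive multiple of $2m_0$ and of all the $2mb_j$. By (F3), $\Sigma$ has a connected cover $\Sigma'$ of degree $t|\chi(\Sigma_0)|$ satisfying (1). Likewise, $\Sigma_0$ has a connected cover of degree $t|\chi(\Sigma)|$ with all boundary degrees equal to $m_0$. In both cases the degree and the number of parts are even.

The two covers have the same Euler characteristic, and by \eqref{eq.count} the same number of boundary components. So they are homeomorphic, and (2) holds with $\mu=m_0\mu_0$.
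\end{proof}

Let $\Heis$ be the integer Heisenberg group, generated by $\mathsf x$ and $\mathsf y$, with central commutator $z=[\mathsf x,\mathsf y]$. Let $\iota$ be its automorphism which inverts $\mathsf x$ and fixes $\mathsf y$, and hence inverts $z$. The group $\sH=\Heis\rtimes\langle\iota\rangle$ is virtually polycyclic, so it is affinely proper.

For $k\geq1$, let $I^{(k)}$ be the graph with vertex set $\sH$ and edges $\{h,hz^k\}$, on which $\sH$ acts by left translation. The component of the identity is the line $\langle z^k\rangle$. So $\zeta\mapsto z^k$ identifies $\sQ$ with a subgroup $\sQ_k$ of $\sW(I^{(k)})\rtimes\sH$, and
\begin{equation}\label{eq.cusp}
\sQ_k\cap\sH=\langle z^k\rangle.
\end{equation}

\begin{proposition}\label{prop.graph}
The fundamental group $\pi$ of a closed graph manifold which is not geometric is affinely proper.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.elem} we may pass to finite covers. So we assume that the pieces are as in (F1), with groups $\pi_v=\pi_1(\Sigma_v)\times\langle f_v\rangle$. After a further double cover if needed, the pieces can be given colors $1$ and $2$ so that the two sides of each JSJ torus have different colors. Each vertex of the Bass--Serre tree then has a color and a well defined fiber, which is a conjugate of some $f_v$.

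$\diamond$ \emph{Edge groups.} Let $T\cong\Z^2$ be the stabilizer of an edge of the tree. The fibers of its two endpoints generate a subgroup of finite index $b_T$. We apply Lemma \ref{lem.surf} to each $\Sigma_v$, with the indices $b_T$ of its boundary tori, and get $m_v$, $\mu_v$ and $\Sigma'_v$. Let $n\geq1$ be a common multiple of all the $b_T$ and $\mu_v$. There is a unique homomorphism
\[\kappa_T=(\kappa_T^1,\kappa_T^2):T\to\langle z\rangle\times\langle z\rangle\]
which sends the fiber of color $1$ to $(z^n,1)$ and the fiber of color $2$ to $(1,z^n)$. These homomorphisms are compatible with conjugation in $\pi$.

$\diamond$ \emph{The target.} Put $k_v=m_vn/\mu_v$. Let $\sW$ be the free product of the groups $\sW(I^{(k_v)})$ over all pieces $v$, and let $\sK=\sW\rtimes\sH$. We write
\[\sK\times\sK=(\sW\times\sW)\rtimes C,\qquad C=\sH\times\sH.\]
For any finitely generated free group $F$ with trivial action of $C$, we claim that the group
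\begin{equation}\label{eq.target}
\big((\sW\times\sW)*F\big)\rtimes C
\end{equation}
is affinely proper. Indeed, take two copies of the family of blocks $I^{(k_v)}$, each block having the group $\sH$. Join every block of the first family to every block of the second. Add three one-vertex blocks with trivial groups, joined to nothing. Then
\[\sW(I)=(\sW\times\sW)*\Z/2*\Z/2*\Z/2.\]
The group $F$ embeds in the free product of the last three factors, and $C$ embeds in $\sP$ by acting diagonally on each family. So \eqref{eq.target} is a subgroup of $\sW(I)\rtimes\sP$, and Theorem \ref{thm.main} proves the claim.

$\diamond$ \emph{Vertex groups.} Let $v$ be a piece of color $1$. Write
\[\pi_1(\Sigma_v)=\Big\langle a_i,a_i',c_j\ \Big|\ \prod_i[a_i,a_i']=\prod_jc_j\Big\rangle,\qquad T_j=\langle c_j,f_v\rangle.\]
Let $t$ be the integer with $z^t=\prod_j\kappa^1_{T_j}(c_j)$. We define $\eta_v:\pi_v\to\Heis$ by
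\[f_v\mapsto z^n,\qquad c_j\mapsto\kappa^1_{T_j}(c_j),\qquad a_1\mapsto\mathsf x,\qquad a_1'\mapsto\mathsf y^t,\]
sending the other generators to the identity. As $z$ is central in $\Heis$, the map $\eta_v$ agrees with $\kappa^1_T$ on the stabilizer $T$ of every edge at this vertex.

Let $\pi'_v=\pi_1(\Sigma'_v)\times\langle f_v\rangle$. Let $\theta_v:\pi_v'\to\sQ_{k_v}\subset\sK$ be trivial on $f_v$ and be given by Lemma \ref{lem.surf} on $\pi_1(\Sigma_v')$. The kernel of $\theta_v$ is $\langle f_v\rangle$, on which $\eta_v$ is injective. Hence
\[\phi_v=(\eta_v,\theta_v):\pi_v'\to\sK\times\sK\]
is injective.

Let $T=\langle c,f_v\rangle$ be the stabilizer of an edge at this vertex, with $c$ conjugate in $\pi_1(\Sigma_v)$ to some $c_j$. Then $T\cap\pi_v'=\langle c',f_v\rangle$, where $c'=c^{m_vb_T}$ is a boundary loop of $\Sigma_v'$. Since $\kappa_T^2(c)=z^{\pm n/b_T}$, we have $\kappa^2_T(c')=z^{\pm m_vn}$. On the other hand, $\theta_v(c')$ is conjugate in $\sQ_{k_v}$ to $z^{\pm k_v\mu_v}=z^{\pm m_vn}$. So there is $g\in\sQ_{k_v}\cup\sQ_{k_v}\iota$ with $\theta_v(c')=g\,\kappa_T^2(c')\,g^{-1}$.

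By \eqref{eq.cusp}, the preimage of $g\sH g^{-1}$ in $\pi_1(\Sigma_v')$ is cyclic. It contains $c'$, which is not a proper power, so it equals $\langle c'\rangle$. With $g_T=(1,g)$, we have shown that
\begin{equation}\label{eq.match}
\phi_v=g_T\,\kappa_T\,g_T^{-1}\ \text{ on }T\cap\pi_v',\qquad\phi_v^{-1}(g_TCg_T^{-1})=T\cap\pi'_v.
\end{equation}
For a piece of color $2$ we exchange the two factors of $\sK\times\sK$, and obtain \eqref{eq.match} in the same way.

$\diamond$ \emph{Assembling.} By (F2), there is a finite index normal subgroup $\pi'$ of $\pi$ with $\pi'\cap\pi_v\subset\pi_v'$ for every piece $v$. Its action on the tree makes it the fundamental group of a finite graph of groups. Each vertex group is conjugate in $\pi$ to some $\pi'\cap\pi_v$, and we map it to $\sK\times\sK$ by this conjugation followed by $\phi_v$. On the edge groups we use the restrictions of the maps $\kappa_T$.

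As these maps are compatible with conjugation, \eqref{eq.match} gives the hypotheses of Lemma \ref{lem.bend}. So $\pi'$ embeds in a group of the form \eqref{eq.target}. Hence $\pi'$, and with it $\pi$, is affinely proper.
\end{proof}

\subsection{General three-manifolds}

\begin{theorem}[refer to Theorem \ref{thm.threeintro}]\label{thm.three}
Let $M$ be a connected three-manifold with finitely generated fundamental group. Then $\pi_1(M)$ is affinely proper.
\end{theorem}
\begin{proof}
By Scott's core theorem \cite{Sco}, we may assume that $M$ is compact. A compact manifold is a retract of its double, so by Lemma \ref{lem.elem} we may assume that $M$ is closed and orientable. By the prime decomposition and Corollary \ref{cor.gp}, we may assume that $M$ is prime. Geometrization leaves four cases.

$\diamond$ The group $\pi_1(M)$ is virtually polycyclic. Then Milnor's theorem applies.

$\diamond$ The manifold $M$ is finitely covered by an oriented circle bundle, of Euler number $t$, over a closed orientable surface $\Sigma$ of genus at least two. The group of this bundle maps to $\Heis$ by sending the fiber to $z$, one pair of standard generators to $\mathsf x$ and $\mathsf y^t$, and the others to the identity. It therefore embeds in $\pi_1(\Sigma)\times\Heis$, which is affinely proper.

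$\diamond$ The manifold $M$ is hyperbolic, or has a hyperbolic JSJ piece. By \cite{Agol,PW}, a finite index subgroup of $\pi_1(M)$ embeds in a finitely generated right-angled Artin group. Corollary \ref{cor.gp} applies.

$\diamond$ The manifold $M$ is a graph manifold which is not geometric. This is Proposition \ref{prop.graph}.
\end{proof}

If $M$ is aspherical, then $\pi_1(M)$ is torsion free. The action is then free, and its quotient is a complete affine manifold homotopy equivalent to $M$.

\appendix
\numberwithin{theorem}{section}
\section{Algebraic homogeneous spaces}

Here we complete the proof of Theorem \ref{thm.crit}. Condition (1) implies condition (3), with $\sG=\GL(\sV)\ltimes\sV$ and $\sH=\GL(\sV)$. The spaces in condition (3) are those of Tomanov's generalization \cite{Tom} of Auslander's conjecture. They include every simply connected nilpotent Lie group with its group of affine transformations.

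\begin{proposition}\label{prop.hom}
Let $\sG$ be a real linear algebraic group and let $\sH$ be a closed subgroup containing a maximal reductive subgroup $\sR$. Any subgroup $\Gamma\subset\sG$ acting properly on $\sG/\sH$ is affinely proper.
\end{proposition}
\begin{proof}
Write $\sG=\sR\ltimes\sU$ with $\sU$ unipotent. Take a faithful algebraic representation $\sE$ of $\sG$ and a composition series, and identify $\gr\sE$ with $\sE$ through an $\sR$-equivariant splitting. The space $\cS$ of splittings becomes the group of all block unipotent matrices. It contains $\sU$ and is normalized by $\sR$. It suffices to show that $\Gamma$ acts properly on $\cS$, since the action on $\cS\times\sE$ is faithful.

Suppose $\gamma\cdot s=s'$ with $s$ and $s'$ in a fixed compact set. Below, ``bounded'' means contained in a compact set depending only on that one. Write $\gamma=ur$ with $u\in\sU$ and $r\in\sR$, so that $\gamma=s'rs^{-1}$. Take a Cartan decomposition $r=kak'$, with $k,k'$ in a maximal compact subgroup and $a$ in the identity component of a fixed split torus. Then
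\[k^{-1}\gamma k'^{-1}=c_1ac_2\in\sU a,\]
where $c_1,c_2\in\cS$ are bounded.

Let $\cS^+$ and $\cS^-$ be the connected subgroups of $\cS$ corresponding to the eigenvalues $>1$ and $\leq1$ of $\mathrm{Ad}(a)$. Only finitely many such pairs occur as $a$ varies. By induction along the lower central series, multiplication $\cS^-\times\cS^+\to\cS$ is a diffeomorphism. The same holds for the subgroups $\sU^\pm=\sU\cap\cS^\pm$ of $\sU$.

Write $c_j=c_j^-c_j^+$. The element $c_1^+(ac_2^-a^{-1})$ is bounded, so it equals $d^-d^+$ with $d^\pm\in\cS^\pm$ bounded. Hence
\[c_1ac_2=n^-an^+,\qquad n^-=c_1^-d^-\in\cS^-,\qquad n^+=(a^{-1}d^+a)c_2^+\in\cS^+,\]
and $n^\pm$ are bounded. As $n^-(an^+a^{-1})$ lies in $\sU$, uniqueness of the decomposition shows that $n^\pm\in\sU$.

Thus $\gamma=(kn^-)\,a\,(n^+k')$, where $a\in\sH$ and the outer factors are bounded in $\sG$. So $\gamma$ sends a point of a fixed compact subset of $\sG/\sH$ into that subset. Only finitely many elements of $\Gamma$ do so.
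\end{proof}

\begin{thebibliography}{DGK24}

\bibitem[AMS02]{AMS} H. Abels, G. A. Margulis and G. A. Soifer, \emph{On the Zariski closure of the linear part of a properly discontinuous group of affine transformations}, J. Differential Geom. 60 (2002), 315--344.

\bibitem[Ago13]{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[Ben96]{Ben} Y. Benoist, \emph{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. 144 (1996), 315--347.

\bibitem[BN19]{BN} F. Berlai and J. de la Nuez Gonz\'alez, \emph{Linearity of graph products}, preprint (2019).

\bibitem[BCS26]{BCS} M. Bridgeman, R. Canary and A. Sambarino, \emph{Bending, entropy and proper affine actions of surface groups}, arXiv:2602.20146.

\bibitem[DDGS20]{DDGS} J. Danciger, T. Drumm, W. Goldman and I. Smilga, \emph{Proper actions of discrete groups of affine transformations}, arXiv:2002.09520.

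\bibitem[DGK20]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Proper affine actions for right-angled Coxeter groups}, Duke Math. J. 169 (2020), 2231--2280.

\bibitem[DGK24]{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, preprint (2024).

\bibitem[Dav08]{Dav} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[Gho20]{Gho} S. Ghosh, \emph{Isospectrality of Margulis--Smilga spacetimes for irreducible representations of real split semisimple Lie groups}, arXiv preprint (2020).

\bibitem[HW99]{HW} T. Hsu and D. T. Wise, \emph{On linear and residual properties of graph products}, Michigan Math. J. 46 (1999), 251--259.

\bibitem[KL98]{KL} M. Kapovich and B. Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998), 841--852.

\bibitem[Kob96]{Kob} T. Kobayashi, \emph{Criterion for proper actions on homogeneous spaces of reductive groups}, J. Lie Theory 6 (1996), 147--163.

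\bibitem[KM16]{KM} P. H. Kropholler and A. Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra 220 (2016), 422--434.

\bibitem[Liu13]{Liu} Y. Liu, \emph{Virtual cubulation of nonpositively curved graph manifolds}, J. Topol. 6 (2013), 793--822.

\bibitem[Mar83]{Mar} G. A. Margulis, \emph{Free properly discontinuous groups of affine transformations}, Dokl. Akad. Nauk SSSR 272 (1983), 785--788.

\bibitem[Mil77]{Mil} J. Milnor, \emph{On fundamental groups of complete affinely flat manifolds}, Adv. Math. 25 (1977), 178--187.

\bibitem[Neu01]{Neu} W. D. Neumann, \emph{Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds}, Algebr. Geom. Topol. 1 (2001), 411--426.

\bibitem[PW18]{PW} P. Przytycki and D. T. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018), 319--347.

\bibitem[Sco73]{Sco} G. P. Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) 7 (1973), 246--250.

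\bibitem[Sha79]{Sha} P. B. Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra 15 (1979), 187--197.

\bibitem[Smi16]{Smi} I. Smilga, \emph{Proper affine actions: a sufficient criterion}, arXiv:1612.08942.

\bibitem[Tom15]{Tom} G. Tomanov, \emph{Properly discontinuous group actions on affine homogeneous spaces}, arXiv:1507.08179.

\bibitem[Vin71]{Vin} E. B. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. 5 (1971), 1083--1119.

\bibitem[WZ10]{WZ} H. Wilton and P. Zalesskii, \emph{Profinite properties of graph manifolds}, Geom. Dedicata 147 (2010), 29--45.

\bibitem[Wis26]{Wis} D. T. Wise, \emph{Linearity of graph manifold groups}, arXiv:2610.13801.

\bibitem[WY26]{WY} X. Wu and S. Ye, \emph{3-manifold groups are linear}, arXiv:2610.17608.

\end{thebibliography}

\end{document}
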